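# Overconvergent modular forms, critical radius and classicality

Claude

*Autonomous unpublished manuscript*

**Résumé.** Nous établissons un critère de classicité sans condition de pente ni de poids, valable en tout nombre premier. Il repose sur une approximation de l'application des périodes de Hodge–Tate par des morphismes algébriques finis.

**Abstract.** We prove a classicality criterion with no condition on slope, weight or ramification. An overconvergent form on a Shimura variety of Hodge type is classical if and only if it extends over the Schubert curves of the Hodge–Tate flag variety. An analogous statement holds in every cohomological degree. In type (C), any form which overconverges beyond the radius $1/e$ is classical, and this radius is optimal. The proof approximates the Hodge–Tate period map by finite algebraic morphisms.

## Introduction

An overconvergent modular form is a section of an automorphic bundle on a small $p$-adic region of a Shimura variety. The basic problem is to recognise the classical ones. On the modular curve, Coleman [Co] found a numerical condition.

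**Theorem (Coleman).** *An overconvergent $U_p$-eigenform of integer weight $k$, whose eigenvalue has valuation less than $k-1$, is classical.*

Buzzard [Bu] and Kassaei [Ka] reproved this by analytic continuation. Their method was carried to PEL varieties at unramified primes in [BPS], and to ramified primes by Bijakowski [Bi]. We recall its shape in type (C). Let $\mathfrak p_i$ be the primes above $p$ of the totally real field, with ramification indices $e_i$ and residue degrees $f_i$. The variety of Iwahori level carries degree functions $\mathrm{Deg}_i\in[0,f_ig]$, and overconvergent forms live near the locus where all of them are maximal. In a first step, every eigenform with nonzero eigenvalues is continued to the region
$$\mathrm{Deg}_i>f_ig-1/e_i\quad\text{for all } i.$$
In a second step, for small slopes, it is continued to the whole variety, and GAGA applies.

Boxer and Pilloni [BP] later improved the slope bounds and treated all cohomological degrees, using the Bruhat stratification of the Hodge–Tate flag variety. Their theorems concern finite slope parts. There are also criteria in terms of Galois representations, for particular groups, due to Kisin [Ki], Pan [Pan], Boxer–Calegari–Gee–Pilloni [BCGP] and Jiang [Ji].

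All these results depend on Hecke operators. We answer the geometric question which underlies them: how far must an arbitrary section be continued before it has to be algebraic? It suffices to pass, by any amount, the point where the first step stops. For rational $\varepsilon>0$, put
$$\mathcal U(\varepsilon)=\bigcup_i\Big\{\mathrm{Deg}_i\ge f_ig-\tfrac1{e_i}-\varepsilon,\quad \mathrm{Deg}_j\ge f_jg-\varepsilon\ \text{ for } j\ne i\Big\}.$$

**Theorem (Theorem 5.1 and Proposition 5.3).** *Consider a variety of type (C) as in [Bi], with arbitrary ramification at $p$. For each $\varepsilon$ there is an $m$ such that every overconvergent form, of any weight, which extends to $\mathcal U(\varepsilon)$ is classical of level $p^m$. If it has finite slope, it is classical of Iwahori level. The statement fails if the radii $1/e_i+\varepsilon$ are replaced by radii smaller than $1/e_i$.*

So a finite slope eigenform always reaches the critical radius, and is classical exactly when it can be continued beyond it. This holds for critical slopes and singular weights too.

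The theorem comes from a more general one. Let $\pi_{\rm HT}$ be the period map to the flag variety $\mathcal F$, and let $Z_r\subset\mathcal F$ be the union of the Bruhat cells of dimension at most $r$.

**Theorem (Corollaries 4.2 and 4.3).** *Consider a Shimura variety of Hodge type, any prime $p$, and any automorphic vector bundle. In the limit over all levels at $p$, the restriction from classical cohomology to overconvergent cohomology along $\pi_{\rm HT}^{-1}(Z_r)$ is bijective in degrees $<r$ and injective in degree $r$.*

*In particular, an overconvergent form is classical if and only if it extends to a neighbourhood of $\pi_{\rm HT}^{-1}(Z_1)$. If the variety is compact, each Bruhat cell has cohomology in a single degree, and the Cousin complex computes all of the coherent cohomology.*

For finite slope parts, the counterpart of this theorem is the vanishing theorem of higher Coleman theory ([BP, Theorem 1.2.1], see also [BCGP, Theorem 4.6.58]). There, vanishing below the dimension of a cell comes from a duality between finite slope parts. That vanishing is what we obtain without any finiteness of slope. We assume neither that the group is quasi-split at $p$ nor that there is an ordinary locus.

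The main step is Proposition 2.2. Given a finite map $a:\mathcal F\to\mathbb P^n$, we construct a finite *algebraic* map from a Shimura variety of finite level to $\mathbb P^n$ which has the same inverse images of the standard affinoids as $a\circ\pi_{\rm HT}$. This reduces the problem to Laurent series on $\mathbb P^n$.

The construction develops Scholze's substitutes for Hasse invariants ([Sch], see also [PS]), which are attached to the standard Plücker coordinates. We need arbitrary coordinates, so that the resulting neighbourhoods can be arbitrarily thin. The lifting of $p$-th powers used for this is familiar from Keel [Ke]. The final statement is modelled on Grothendieck's Lefschetz theorems [SGA2], which Fan [Fan] has proved along the boundary of Siegel varieties.

Our criterion is geometric. It does not give a new slope bound or a Galois-theoretic criterion, and we translate it into degrees only in type (C).

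Section 1 fixes the notation. Section 2 constructs the algebraic maps, and Section 3 describes the skeleta $Z_r$ and their tubes. Section 4 proves the general theorem, and Section 5 treats type (C). The appendix recalls a vanishing result at the boundary.

## 1. Shimura varieties and modular forms

### 1.1. Shimura data

We work over $C=\mathbb C_p$, with $v(p)=1$. Analytic spaces are adic spaces.

Fix a Shimura datum of Hodge type with group $G\subset\mathrm{GSp}_{2g_0}$ and dimension $n\geq1$. Fix a neat tame level, contained in a principal congruence subgroup of level at least $3$. Let $\mathcal A_m$ be the Siegel variety of level $\Gamma(p^m)$, and $X_m$ the Shimura variety of level $G(\mathbb Q_p)\cap\Gamma(p^m)$. The map $X_m\to\mathcal A_m$ is finite.

Let $\mathcal A_m^*$ be the minimal compactification and $X_m^*$ its normalisation in $X_m$. The Hodge line bundle $\omega$ is ample on $X_m^*$. We write $\overline X_m$ for a smooth projective toroidal compactification, and $\rho:\overline X_m\to X_m^*$ for the projection.

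Throughout, $\mathcal V$ is the canonical extension [Ha] to $\overline X_m$ of the automorphic bundle attached to a representation of the Levi subgroup of the datum. These bundles are stable under duals, and under pullback when the level or the cone decomposition is refined.

### 1.2. The period map

Let $\mathrm{Fl}$ be the Lagrangian Grassmannian of $C^{2g_0}$, with its Plücker bundle $\mathcal O(1)$.

**Theorem 1.1** ([Sch, Theorems III.1.2 and III.3.18]). *There are a perfectoid space $\mathcal A_\infty^*$, with underlying space $\varprojlim|\mathcal A_m^*|$, and a morphism $\pi_{\rm HT}:\mathcal A_\infty^*\to \mathrm{Fl}$ such that:*

1. *$\pi_{\rm HT}^*\mathcal O(1)=\omega$.*
2. *A $C$-point $A$ outside the boundary is sent to the Hodge–Tate filtration $\mathrm{Lie}\,A\subset T_pA\otimes C$.*
3. *$\mathrm{Fl}$ has a finite affinoid cover whose inverse images $\mathcal W_J$ are affinoid. For large $m$ these come from affinoids $\mathcal W_{J,m}\subset\mathcal A_m^*$, and $\varinjlim_m\mathcal O(\mathcal W_{J,m})$ is dense in $\mathcal O(\mathcal W_J)$.*

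Put $X_\infty^*=\varprojlim|X_m^{*,\rm an}|$ and $X_\infty(C)=\varprojlim X_m(C)$. By [CS, Theorem 2.1.3], $\pi_{\rm HT}$ sends $X_\infty(C)$ into a flag variety $\mathcal F=G_C/P\subset\mathrm{Fl}$ of dimension $n$. Every nonempty open subset of $X_\infty^*$ contains a point of $X_\infty(C)$. Hence $\pi_{\rm HT}$ sends all of $X_\infty^*$ into $\mathcal F$.

### 1.3. Overconvergent cohomology

Let $\overline X_\infty$ be the inverse limit of the spectral spaces $|\overline X_m^{\rm an}|$, over all $m$ and all cone decompositions. It maps to $X^*_\infty$, hence to $\mathcal F$. It carries the direct limit $\mathcal V_\infty$ of the inverse images of the sheaves $\mathcal V$.

**Definition 1.2.** For a locally closed subvariety $S\subset\mathcal F$, let $\mathcal V_S$ be the restriction of $\mathcal V_\infty$ to $\pi_{\rm HT}^{-1}(S)$, extended by zero. Put
$$H^i_c(S,\mathcal V)^\dagger=H^i(\overline X_\infty,\mathcal V_S).$$
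We omit the index $c$ when $S$ is closed.

If $Z$ is closed, then $\pi_{\rm HT}^{-1}(Z)$ is an intersection of quasi-compact opens. Cohomology commutes with such limits of spectral spaces, so
$$H^i(Z,\mathcal V)^\dagger=\varinjlim H^i(\mathcal U,\mathcal V). \tag{1}$$
Here $\mathcal U$ runs over the quasi-compact opens of the $\overline X_m^{\rm an}$ which contain the image of $\pi_{\rm HT}^{-1}(Z)$.

For $Z=\mathcal F$, GAGA identifies this with the classical cohomology
$$H^i(\mathcal V)^{\rm cl}=\varinjlim_m H^i(\overline X_m,\mathcal V).$$
For $Z$ a rational point and $i=0$, we get the usual overconvergent forms, of all levels at $p$.

## 2. Integral structures

### 2.1. Lifting sections

Let $E/\mathbb Q_p$ be a finite extension.

**Lemma 2.1.** *Let $\mathcal Y$ be flat and projective over $O_E$. Let $\mathcal L$ be a line bundle on $\mathcal Y$ such that $\mathcal L/p$ is generated by global sections. Suppose that some ample line bundle $\mathcal M$ on $\mathcal Y$ has the same generic fibre as $\mathcal L^b$, with $b\ge1$. Then there is an $N\geq1$ such that, for all $t\in H^0(\mathcal Y,\mathcal L/p)$, the section $t^N$ lifts to $H^0(\mathcal Y,\mathcal L^N)$.*

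*Proof.* The bundle $\mathcal L$ is nef on the special fibre. By Fujita's vanishing theorem [Fu], there is an $a\geq1$ such that $H^1(\mathcal L^j\otimes\mathcal M^a)$ vanishes on the special fibre for all $j\ge0$. By Nakayama's lemma it also vanishes on $\mathcal Y$.

The bundles $\mathcal L^{ab}$ and $\mathcal M^a$ have the same generic fibre. So there are maps $\mathcal L^{ab}\to\mathcal M^a\to\mathcal L^{ab}$ whose composite is $p^c$, for some $c$. For $N\ge ab$, multiplication by $p^c$ on $H^1(\mathcal Y,\mathcal L^N)$ then factors through $H^1(\mathcal Y,\mathcal L^{N-ab}\otimes\mathcal M^a)=0$. The exponent $c$ does not depend on $N$.

Take $N=p^u\geq ab$ with $u\ge c$. The $N$-th powers of the local lifts of $t$ agree modulo $p^{u+1}$. They define a section of $\mathcal L^N/p^{u+1}$, with some boundary class $\delta\in H^1(\mathcal Y,\mathcal L^N)$. The obstruction to lifting its reduction modulo $p$ is $p^u\delta=0$. ∎

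### 2.2. Algebraic approximation of the period map

The standard affinoids of $\mathbb P^n$ are
$$D_j=\{x:\ |x_i|\le|x_j|\text{ for all }i\},\qquad 0\le j\le n.$$

**Proposition 2.2.** *Let $a_0,\dots,a_n\in H^0(\mathrm{Fl},\mathcal O(k))$, with $k\geq1$, have no common zero on $\mathcal F$. Let $a:\mathcal F\to\mathbb P^n$ be the resulting map. There are an integer $m$ and a finite morphism of algebraic varieties $s:X_m^*\to\mathbb P^n$ such that, for every $j$, the inverse images of $D_j$ in $X_\infty^*$ under $s$ and under $a\circ\pi_{\rm HT}$ are equal.*

*Proof.* We first approximate locally. View the $a_j$ as sections of $\omega^k$ on $\mathcal A^*_\infty$. By Theorem 1.1(3), sections of finite level are dense in $H^0(\mathcal W_J,\omega^k)$. Moreover $\max_i|a_i|$ is bounded below on the part of $\mathcal W_J$ lying over $\mathcal F$. So for large $m$ there are sections $t_{j,J}\in H^0(\mathcal W_{J,m},\omega^k)$ such that
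$$|t_{j,J}-a_j|\le|p|\max_i|a_i| \tag{2}$$
at all points of $\mathcal W_J$ over $\mathcal F$. At such a point, the families $(|t_{j,J}|)_j$ and $(|a_j|)_j$ have the same maximum, attained at the same indices.

Let $U_J$ be the inverse image of $\mathcal W_{J,m}$ in $X_m^{*,\rm an}$. The space $X^*_\infty$ surjects onto $X_m^{*,\rm an}$. Hence the $t_{j,J}$ have no common zero on $U_J$, and
$$|t_{j,J}-t_{j,J'}|\le|p|\max_i|t_{i,J}|\quad\text{on }U_J\cap U_{J'}. \tag{3}$$
Let $U_{J,j}\subset U_J$ be the quasi-compact open where $|t_{j,J}|$ is maximal among the $|t_{i,J}|$. As $\overline{\mathbb Q}_p$ is dense in $C$, we may assume that all these data are defined over a finite extension $E$ of $\mathbb Q_p$.

We now construct a model. Embed $X_m^*$ in projective space by a power of $\omega^k$, and take its closure over $O_E$. After a blow-up centred in the special fibre, each $U_{J,j}$ is the generic fibre of a formal open [BL, Lemma 4.4]. Let $\mathcal Y$ be the normalisation of this blow-up. The relatively ample bundle of the blow-up is trivial on the generic fibre. So $\mathcal Y$ has an ample line bundle whose generic fibre is a power of $\omega^k$.

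Since $\mathcal Y$ is normal, the functions on a formal open are the functions bounded by $1$ on its generic fibre. By (3), the quotients $t_{j,J}/t_{j',J'}$ are therefore units on the overlaps of the opens $U_{J,j}$. They define a formal line bundle $\mathcal L$, generated by $t_{j,J}$ over $U_{J,j}$. By Grothendieck's existence theorem it is algebraic, and its generic fibre is $\omega^k$.

By (3) again, for fixed $j$ the $t_{j,J}$ glue to a section $t_j$ of $\mathcal L/p$. These sections generate $\mathcal L/p$. Lemma 2.1 provides lifts $s_j\in H^0(\mathcal Y,\mathcal L^N)$ of the $t_j^N$.

The $s_j$ generate $\mathcal L^N$, so they define a morphism $s:X_m^*\to\mathbb P^n$. It is finite because $s^*\mathcal O(1)=\omega^{kN}$ is ample. At a point of $U_J$, the value $|s_j|$ is maximal if and only if $|t_{j,J}|$ is. By (2), this happens if and only if $|a_j|$ is maximal. ∎

## 3. Decomposition of the flag variety

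### 3.1. Schubert skeleta

Choose any Borel subgroup $B_G$ of $G_C$. Its orbits on $\mathcal F$ are the Bruhat cells $C_w$, of dimension $\ell(w)$. Put
$$Z_r=\bigcup_{\ell(w)\le r}C_w,\qquad Z_{-1}=\emptyset.$$
Thus $Z_0$ is a point, $Z_1$ is a union of projective lines, and $Z_n=\mathcal F$. The next lemma uses a standard device from the theory of Hodge algebras [DEP].

**Lemma 3.1.** *For some $k\geq1$ there are $a_0,\dots,a_n\in H^0(\mathrm{Fl},\mathcal O(k))$, without common zero on $\mathcal F$, such that for every $r$ we have, as sets,*
$$Z_r=\mathcal F\cap\{a_{r+1}=\dots=a_n=0\}.$$

*Proof.* Choose $k$ so that all sections of $\mathcal O(k)$ on $\mathcal F$ extend to $\mathrm{Fl}$. Let $p_w\in H^0(\mathcal F,\mathcal O(k))$ be the extremal weight vector indexed by $w$. It vanishes nowhere on $C_w$, and it vanishes on $C_{w'}$ unless $w'\ge w$. Let $a_j$ extend $\sum_{\ell(w)=j}p_w$. The zero set of $a_j$ in $Z_j$ is then exactly $Z_{j-1}$. The lemma follows by descending induction on $r$. ∎

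### 3.2. Tubes in projective space

Put $\mathcal T_r=D_0\cup\dots\cup D_r\subset\mathbb P^{n,\rm an}$.

**Lemma 3.2.** *Let $\mathcal K$ be a bounded complex of sums of line bundles on $\mathbb P^n$, placed in degrees $\ge0$. Then $H^i(\mathbb P^n,\mathcal K)\to H^i(\mathcal T_r,\mathcal K)$ is bijective for $i<r$ and injective for $i=r$.*

*Proof.* We may assume $r<n$. The assertion says that the cone of the restriction map has cohomology only in degrees $\ge r$. This property is stable under extensions and under shifts to the right. So it suffices to treat $\mathcal K=\mathcal O(k)$, in degree $0$.

Consider the Čech complex of the cover $D_0,\dots,D_r$. It is a completed direct sum over the monomials $x^\nu$ of degree $k$ with $\nu_j\ge0$ for $j>r$. The summand of $x^\nu$ depends only on the set $I=\{j\le r:\nu_j<0\}$. If $I$ is empty, it has one-dimensional cohomology, in degree $0$. If $I=\{0,\dots,r\}$, it is concentrated in degree $r$. Otherwise it is contractible.

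There are finitely many sets $I$, so the contractions pass to the completion. Thus for $r\geq1$, the space $H^0(\mathcal T_r,\mathcal O(k))$ consists of polynomials, and $H^i(\mathcal T_r,\mathcal O(k))=0$ for $0<i<r$. Finally, restriction is injective on $H^0$, and $H^i(\mathbb P^n,\mathcal O(k))=0$ for $0<i<n$. ∎

## 4. Classicality

### 4.1. The theorem at finite level

**Theorem 4.1.** *Let $0\le r\le n$, and let $V$ be an open neighbourhood of $Z_r$ in $\mathcal F^{\rm an}$. There are an integer $m$ and a quasi-compact open $\mathcal U\subset X_m^{*,\rm an}$ with the following properties.*

1. *The inverse image of $\mathcal U$ in $X^*_\infty$ contains $\pi_{\rm HT}^{-1}(Z_r)$ and is contained in $\pi_{\rm HT}^{-1}(V)$.*
2. *For $m'\ge m$, let $\overline{\mathcal U}$ be the inverse image of $\mathcal U$ in $\overline X_{m'}^{\rm an}$. For every $\mathcal V$, the map $H^i(\overline X_{m'},\mathcal V)\to H^i(\overline{\mathcal U},\mathcal V)$ is bijective for $i<r$ and injective for $i=r$.*
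3. *If the Shimura variety is compact, then $H^i(\overline{\mathcal U},\mathcal V)=0$ for $i>r$.*

*Proof.* Take the $a_j$ of Lemma 3.1. The quasi-compact opens
$$V_c=\Big\{\max_{j>r}|a_j|\le|p|^c\max_{j\le r}|a_j|\Big\}\subset\mathcal F^{\rm an}$$
decrease with $c$, and their intersection is $Z_r^{\rm an}$. By compactness of the constructible topology, some $V_c$ lies in $V$. Replace $a_j$ by $p^{-c}a_j$ for $j>r$, so that $V_c=a^{-1}(\mathcal T_r)$. Let $s$ be given by Proposition 2.2, and put $\mathcal U=s^{-1}(\mathcal T_r)$. This gives (1).

Let $\phi:\overline X_{m'}\to\mathbb P^n$ be the composite of $\rho$, of the finite map $X^*_{m'}\to X^*_m$, and of $s$. It is a proper map between smooth varieties of dimension $n$. Grothendieck duality gives
$$R\phi_*\mathcal V\simeq R\mathcal Hom\big(R\phi_*(\mathcal V^\vee\otimes\Omega^n),\ \Omega^n_{\mathbb P^n}\big).$$
By Lemma 6.1 and the finiteness of $s$, the complex $R\phi_*(\mathcal V^\vee\otimes\Omega^n)$ is a single sheaf, in degree $0$. By the syzygy theorem, this sheaf has a finite resolution by sums of line bundles. Dualising, we represent $R\phi_*\mathcal V$ by a bounded complex of sums of line bundles in degrees $\ge0$.

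Proper direct images commute with analytification, so
$$H^i(\overline{\mathcal U},\mathcal V)=H^i(\mathcal T_r,R\phi_*\mathcal V).$$
Lemma 3.2 now gives (2). In the compact case $\phi$ is finite, so $\overline{\mathcal U}$ is a union of $r+1$ affinoids. This gives (3). ∎

Passing to the limit in (1) gives the following.

**Corollary 4.2.** *The map $H^i(\mathcal V)^{\rm cl}\to H^i(Z_r,\mathcal V)^\dagger$ is bijective for $i<r$ and injective for $i=r$. In particular $H^0(\mathcal V)^{\rm cl}=H^0(Z_1,\mathcal V)^\dagger$. In the compact case, $H^i(Z_r,\mathcal V)^\dagger=0$ for $i>r$.*

### 4.2. Cells and the Cousin complex

**Corollary 4.3.**

1. *We have $H^i_c(C_w,\mathcal V)^\dagger=0$ for $i<\ell(w)$.*
2. *The following sequence is exact:*
$$0\to H^0(\mathcal V)^{\rm cl}\to H^0(Z_0,\mathcal V)^\dagger\to\bigoplus_{\ell(w)=1}H^1_c(C_w,\mathcal V)^\dagger .$$
3. *For every closed union of cells $Z$, the map $H^i(Z,\mathcal V)^\dagger\to H^i(Z\cap Z_r,\mathcal V)^\dagger$ is bijective for $i<r$ and injective for $i=r$.*
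4. *In the compact case, $H^i_c(C_w,\mathcal V)^\dagger=0$ for $i\ne\ell(w)$. The groups $H^i(\mathcal V)^{\rm cl}$ are then the cohomology of a complex whose term of degree $r$ is $\bigoplus_{\ell(w)=r}H^r_c(C_w,\mathcal V)^\dagger$.*

*Proof.* There are exact sequences of sheaves
$$0\to\bigoplus_{\ell(w)=r}\mathcal V_{C_w}\to\mathcal V_{Z_r}\to\mathcal V_{Z_{r-1}}\to0 .$$
By Corollary 4.2, the last arrow is bijective on $H^i$ for $i<r-1$ and injective for $i=r-1$. This gives (1). The case $r=1$ gives (2).

For (3), filter the kernel of $\mathcal V_Z\to\mathcal V_{Z\cap Z_r}$ by sheaves $\mathcal V_{C_w}$ with $\ell(w)>r$, and apply (1).

In the compact case, the same long exact sequences give vanishing above $\ell(w)$. The spectral sequence of the filtration by the $Z_r$ then has a single row, which proves (4). ∎

**Remark 4.4.** Suppose that $\mathcal F=\prod_\sigma\mathcal F_\sigma$, as for Hilbert–Siegel varieties, and let $S$ be a set of indices. Apply (3) to the product of the $\mathcal F_\sigma$ for $\sigma\in S$ with the base points of the other factors. It shows that a form extends in all the directions of $S$ together as soon as it extends over the Schubert curve of each one.

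## 5. The case of varieties of type (C)

### 5.1. Data and statement

We take the data of [Bi, §1]. The algebra $B$ has totally real centre $F$, and $O_B\otimes\mathbb Z_p=\prod_iM_t(O_{F_i})$, where $F_i$ is the completion of $F$ at $\mathfrak p_i$. The self-dual lattice is $\Lambda=\bigoplus_i\Lambda_i$. Under Morita equivalence, $\Lambda_i$ corresponds to a symplectic $O_{F_i}$-module of rank $2g$.

The variety $X_{Iw}$ classifies abelian varieties $A$ with this PEL structure and with isotropic flags $H_{i,1}\subset\dots\subset H_{i,g}\subset A[\mathfrak p_i]$. The sheaves of modular forms $\omega^\kappa$ on $\overline X_{Iw}$ are among the bundles $\mathcal V$.

For $A$ over $C$, let $\widetilde G$ be its Raynaud extension over $O_C$. The *finite part* $\widetilde H$ of a subgroup $H\subset A[p]$ is the schematic closure of $H\cap\widetilde G[p](C)$. By definition,
$$\mathrm{Deg}_i=\tfrac1t\deg\widetilde H_{i,g},$$
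where $\deg$ is the degree of Fargues [Fa1]. These functions extend to $\overline X_{Iw}^{\rm an}$, and $\mathcal U(\varepsilon)$ is a quasi-compact open [Bi, §2.1].

The multiplicative locus is the locus where all the $\mathrm{Deg}_i$ are maximal. There, the multiplicative part $\mathcal G^\mu$ of $\widetilde G[p^\infty]$ has height $\dim A$, and $H_{i,g}=\mathcal G^\mu[\mathfrak p_i]$.

Fix an $O_B$-stable Lagrangian summand $\Lambda^+=\bigoplus_i\Lambda_i^+$ of $\Lambda$. Let $Y_m\to X_{Iw}$ classify the Lagrangian subgroups $H\subset A[p^m]$ which are $O_B$-isomorphic to $\Lambda^+/p^m$ and satisfy $H[\mathfrak p_i]=H_{i,g}$ for all $i$. Over the multiplicative locus, $\mathcal G^\mu[p^m]$ defines a section $\mathrm{can}$ of $Y_m$.

An overconvergent form is *classical of level $p^m$* if, on the multiplicative locus, it is the pullback under $\mathrm{can}$ of a classical form on $Y_m$. By the identity theorem, an overconvergent form is determined by its values at the $C$-points of that locus outside the boundary.

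Put $U_p=\prod_iU_{\mathfrak p_i}^{e_i}$. A form has *finite slope* if it is killed by a polynomial in $U_p$ with nonzero constant term.

**Theorem 5.1.** *For each rational $\varepsilon>0$ there is an integer $m$ such that, for every weight $\kappa$ and every $f\in H^0(\mathcal U(\varepsilon),\omega^\kappa)$:*

1. *$f$ is classical of level $p^m$;*
2. *$U_p^mf$ is classical on $X_{Iw}$. If $f$ has finite slope, then $f$ itself is classical on $X_{Iw}$.*

In particular, the overconvergent forms of a given weight which extend to $\mathcal U(\varepsilon)$ form a finite-dimensional space.

The variety $X_{Iw}$ is a finite union of Shimura varieties of Hodge type, and we argue on each of them. By averaging over a finite Galois cover, we may shrink the tame level. So §1 applies, and $X_m$ classifies the $O_B$-linear symplectic similitudes $\Lambda/p^m\simeq A[p^m]$. The choice of a flag in $\Lambda^+$ gives Galois covers $X_m\to Y_m$.

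### 5.2. Degrees and periods

Fix a point of $X_\infty(C)$, and identify $T_pA$ with $\Lambda$. Let $W$ be its period, and put $W^\circ=W\cap(\Lambda\otimes O_C)$. We show that the degree is large when $W$ is close to containing a given subspace.

**Lemma 5.2.** *Let $\Lambda'$ be an $O_B$-stable direct summand of $\Lambda_j$, and put $H'=\mathfrak p_j^{-1}\Lambda'/\Lambda'\subset A[\mathfrak p_j]$. Let $u\ge1$. Suppose that $\Lambda'\otimes O_C$ has a direct summand $S$ of rank $d$ contained in $W^\circ+p^u\Lambda\otimes O_C$. Then*
$$\deg\widetilde H'\ \ge\ \frac d{e_j}-\frac{2\dim A}u .$$

*Proof.* Put $\mathcal G=\widetilde G[\mathfrak p_j^\infty]$ and $T=T_p\mathcal G$, a direct summand of $\Lambda_j$. By [Sch, Proposition III.3.1], the $j$-th component of $W$ is the kernel of the Hodge–Tate map $T\otimes C\to\omega_{\mathcal G^D}\otimes C$.

Let $H\subset\mathcal G[p^u]$ be the schematic closure of $(p^{-u}\Lambda'/\Lambda')\cap(p^{-u}T/T)$. Put $\mathcal G'=\mathcal G/H$ and $T'=T_p\mathcal G'$. Then
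$$T'/T=H(C),\qquad \omega_{\mathcal G'^D}/\omega_{\mathcal G^D}=\omega_{H^D}.$$
So the Hodge–Tate map of $\mathcal G'$ induces a map
$$\beta:H(C)\otimes O_C\longrightarrow\omega_{H^D}.$$

We measure torsion $O_C$-modules by their length, normalised so that $O_C/p$ has length $1$. The source of $\beta$ has length $\mathrm{ht}\,H$, and its target has length $\deg H^D=\mathrm{ht}\,H-\deg H$. The cokernel of the Hodge–Tate map of a $p$-divisible group over $O_C$ is killed by $p^2$ [Fa2, Théorème II.1.1]. Hence the cokernel of $\beta$ has length at most $2\dim A$.

Next we bound the kernel from below. Let $y\in S$, and write $y=w+p^u\lambda$, with $\lambda\in\Lambda_j\otimes O_C$ and $w\in W^\circ\cap(T\otimes O_C)$. Modulo $\Lambda\otimes O_C$, the elements $p^{-u}y$ and $p^{-u}w$ have the same class. This class lies in both $(p^{-u}\Lambda'/\Lambda')\otimes O_C$ and $(p^{-u}T/T)\otimes O_C$. By flatness of $O_C$ over $\mathbb Z_p$, it lies in $H(C)\otimes O_C$. It is killed by $\beta$, since $w\in W$.

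Thus $\ker\beta$ contains $p^{-u}S/S$, which has length $ud$. Comparing lengths gives
$$\deg H\ge ud-2\dim A. \tag{4}$$

Finally, let $H_k$ be the closure of $H(C)[\mathfrak p_j^k]$, for $0\le k\le e_ju$. Then $H_1=\widetilde H'$ and $H_{e_ju}=H$. The $(k-1)$-st power of a uniformiser induces a map $H_k/H_{k-1}\to H_1$ which is injective on the generic fibre. The degree is nonnegative and additive, and it does not decrease under a morphism which is a generic isomorphism [Fa1]. So $\deg(H_k/H_{k-1})\le\deg H_1$. Therefore $\deg H\le e_ju\deg\widetilde H'$, and (4) gives the result. ∎

### 5.3. End of the proof

The flag variety $\mathcal F$ is a product of Lagrangian Grassmannians of genus $g$, indexed by the embeddings $\sigma:F\to C$. Choose $B_G$ fixing the point $x_0=\Lambda^+\otimes C$.

The skeleton $Z_1$ has one line for each $\sigma$. This line consists of the $W\in\mathcal F$ containing a certain $O_B$-stable subspace of $x_0$ of codimension $t$. Under Morita equivalence, that subspace is a hyperplane in the $\sigma$-component and is everything in the other components. Let $S_\sigma$ be its intersection with $\Lambda\otimes O_C$.

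Suppose that $\sigma$ lies over $\mathfrak p_i$. The $j$-th component of $S_\sigma$ is a direct summand of $\Lambda_j^+\otimes O_C$. Its rank is $te_jf_jg$ for $j\ne i$, and $t(e_if_ig-1)$ for $j=i$.

The condition $S_\sigma\subset W^\circ+p^u\Lambda\otimes O_C$ is the vanishing modulo $p^u$ of a map of vector bundles on the integral Grassmannian. It therefore defines a quasi-compact open neighbourhood $V_\sigma$ of the corresponding line. Take $u\ge2\dim A/\varepsilon$ and $V=\bigcup_\sigma V_\sigma$. By Lemma 5.2, applied to each $\Lambda'=\Lambda^+_j$, every point of $X_\infty(C)$ with period in $V$ maps to $\mathcal U(\varepsilon)$.

Apply Theorem 4.1 with $r=1$. We obtain $m$ and $\overline{\mathcal U}\subset\overline X_m^{\rm an}$, where the cone decomposition is chosen so that $\overline X_m$ maps to $\overline X_{Iw}$.

We claim that all of $\overline{\mathcal U}$ maps to $\mathcal U(\varepsilon)$. We have just seen this for its $C$-points outside the boundary. The points of $\overline{\mathcal U}$ where it fails form a constructible set. If this set were nonempty it would contain a $C$-point. It would then contain all nearby $C$-points, and so one outside the boundary. This proves the claim.

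Now let $f\in H^0(\mathcal U(\varepsilon),\omega^\kappa)$. By Theorem 4.1, its pullback to $\overline{\mathcal U}$ is the restriction of a classical form $\Phi\in H^0(\overline X_m,\omega^\kappa)$.

Let $x$ be a multiplicative point of $X_{Iw}(C)$. The stabiliser of $\Lambda^+$ is a smooth group scheme. So every point of $X_m$ above $\mathrm{can}(x)$ lifts to a trivialisation of $T_pA$ carrying $\Lambda^+$ to $T_p\mathcal G^\mu$. The period of this lift is $x_0\in Z_1$. Hence $\Phi$ and $f$ agree at every point above $\mathrm{can}(x)$. The average of $\Phi$ over the Galois group of $X_m/Y_m$ is then a classical form $\Psi$ on $Y_m$ with $\mathrm{can}^*\Psi=f$. This proves (1).

The correspondence $U_p^m$ classifies pairs $(x,L)$, where $L\subset A[p^m]$ is an $O_B$-stable Lagrangian subgroup which meets every $H_{i,g}$ trivially. Its projections are $p_1(x,L)=x$ and $p_2(x,L)=A/L$. The subgroup $A[p^m]/L$ of $A/L$ defines a lift $\widetilde p_2$ of $p_2$ to $Y_m$.

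If $x$ is multiplicative, $L$ is a complement of $\mathcal G^\mu[p^m]$. So $A[p^m]/L$ is the multiplicative subgroup of $(A/L)[p^m]$, and $\widetilde p_2=\mathrm{can}\circ p_2$. Let $q:A\to A/L$ be the universal isogeny. Up to the normalising constant, we get on the multiplicative locus
$$U_p^mf=\mathrm{Tr}_{p_1}\big(q^*\widetilde p_2^{\,*}\Psi\big).$$
The right side is defined on all of $X_{Iw}$ and is bounded. It is therefore a classical form [Bi, §1.4].

If $f$ has finite slope, it is a linear combination of the $U_p^kf$ with $k\ge m$. This proves (2), and Theorem 5.1. ∎

### 5.4. Optimality

By [Bi, §4.1], an eigenform for the $U_{\mathfrak p_i}$ with nonzero eigenvalues extends to the region where $\mathrm{Deg}_i>f_ig-1/e_i$ for all $i$. Theorem 5.1 says that it is classical if and only if it extends to some $\mathcal U(\varepsilon)$. No smaller radii would do.

**Proposition 5.3.** *Let $\delta_i$ be rational numbers with $0<\delta_i<1/e_i$. The region $\mathcal R=\{\mathrm{Deg}_i\ge f_ig-\delta_i\text{ for all }i\}$ carries forms of weight $0$ which are not classical of any level.*

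*Proof.* Let $h$ be a classical form lifting a power of the Hasse invariant of the Siegel variety. We have $|h|=1$ on the multiplicative locus. So $|h|\ge|p|$ on a strict neighbourhood $\mathcal N$ of that locus. By [Bi, Proposition 2.8 and Corollary 2.10], some $U_p^k$ maps $\mathcal R$ into $\mathcal N$.

Let $\widetilde h$ be the norm along $p_1$ of $q^*p_2^*h$, for the correspondence $U_p^k$. It is a bounded section of a positive power of $\omega$, hence a classical form. The norm of $q^*$ on $\omega$ is $|p|^{\deg\widetilde L}$, which is bounded below. So $|\widetilde h|$ is bounded below on $\mathcal R$.

Since $\omega$ is ample on the minimal compactification, there is a classical form $h'$ of the same weight as some $\widetilde h^{\,j}$ such that $h'/\widetilde h^{\,j}$ is nonconstant on each connected component of $X_{Iw}$ meeting $\mathcal R$. This quotient is analytic on $\mathcal R$. It is not locally constant on the multiplicative locus, which is open and nonempty. Classical forms of weight $0$ are locally constant, whatever their level. ∎

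**Remark 5.4.** For the Siegel variety we can choose $Z_1=\{W\supset\Lambda'\otimes C\}$, with $\Lambda'$ isotropic of rank $g-1$. Consider the parahoric level given by an isotropic subgroup $H'$ of order $p^{g-1}$. Take a section on a strict neighbourhood of the locus where $H'$ is multiplicative. Lemma 5.2 and Theorem 4.1 show, exactly as above, that it agrees along $\pi_{\rm HT}^{-1}(Z_1)$ with a classical form of some level. For $g=2$ this is the Klingen locus studied by Pilloni [Pi], whose classicality theorem assumes small slope.

## 6. Appendix: vanishing at the boundary

The following lemma is known. For PEL varieties see [LS], whose method we follow.

**Lemma 6.1.** *We have $R^i\rho_*(\mathcal V\otimes\Omega^n_{\overline X_m})=0$ for $i>0$.*

*Proof.* Let $\omega_A$ be the canonical extension of the Hodge bundle. It has rank $g_0$ and determinant $\rho^*\omega$, and it is nef by the semipositivity theorem [Kaw].

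The Levi subgroup of $G$ embeds in $\mathrm{GL}_{g_0}\times\mathbb G_m$, and the similitude character gives the trivial bundle. So every irreducible $\mathcal V$ is a direct summand of some $\omega_A^{\otimes j}\otimes\rho^*\omega^{-j'}$. By the projection formula, it suffices to treat $\mathcal V=\omega_A^{\otimes j}$.

Let $\mathbf P$ be the $j$-fold fibre product of $\mathbb P(\omega_A)$ over $\overline X_m$. For $b\ge1$, the line bundle
$$\mathcal N_b=\mathcal O(g_0+1,\dots,g_0+1)\otimes\omega^b$$
is nef and big on $\mathbf P$. The derived direct image of $K_{\mathbf P}\otimes\mathcal N_b$ on $\overline X_m$ is $\mathcal V\otimes\Omega^n\otimes\rho^*\omega^{b+j}$. By the Kawamata–Viehweg theorem, this sheaf has no higher cohomology.

For large $b$, its $i$-th cohomology group is the space of sections of the globally generated sheaf $R^i\rho_*(\mathcal V\otimes\Omega^n)\otimes\omega^{b+j}$ on $X_m^*$. This sheaf therefore vanishes for $i>0$. ∎
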